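\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\overline\partial_b}
\newcommand{\cC}{\mathscr C}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\alph{enumi})}

\begin{document}
\title[Szeg\H{o} projections on non-embeddable CR manifolds]
{On the irregularity of the Szeg\H{o} projection on non-embeddable CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Szeg\H{o} projection of a compact, real analytic, strictly
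pseudoconvex CR manifold need not be globally regular. Every closed contact
three-manifold carries, for every $m\geq2$, such a CR structure whose
Szeg\H{o} projection has rank $m$ and is unbounded on $L^p$ for all $p\neq2$
and on the Sobolev spaces $H^s$ for all $s>0$. These structures approximate
every embeddable one. We also construct real analytic structures with an
infinite dimensional space of CR functions of class $\cC^k$ and no non-constant
smooth CR function. As an application, we show that smooth functions need not
be dense in the kernel of the CR Paneitz operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}\label{s-intro}

Let $(X,T^{1,0}X)$ be a compact connected strictly pseudoconvex CR manifold
with a smooth volume form. The kernel of the Kohn Laplacian $\Box_b$ on
functions consists of the $u\in L^2(X)$ with $\db u=0$. We are concerned with
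the mapping properties of the Szeg\H{o} projection
$\Pi:L^2(X)\to\Ker\Box_b$.

These are well understood when $X$ can be CR embedded in some $\C^N$. Then
$\Box_b$ has closed range \cite{Ko86}, and $\Pi$ is a Fourier integral operator
with complex phase \cite{BS76} and a Heisenberg pseudodifferential operator of
order zero \cite{BG88}. It has infinite rank, it preserves $\cC^\infty(X)$, and
it is bounded on every Sobolev space $H^s(X)$ and on $L^p(X)$ for
$1<p<\infty$, cf.\ \cite{PS77}. By Boutet de Monvel's embedding theorem
\cite{BdM75}, this covers all $X$ of dimension at least five.

In dimension three a generic structure is not embeddable \cite{BE90}, and much
less is known. Burns \cite{Bu79} observed that $\Pi$ is not pseudolocal on
Rossi's sphere \cite{Ros65}. It still preserves $\cC^\infty$, $H^s$ and $L^p$
there, since all CR functions come from an embeddable quotient. Barrett
\cite{Ba88} found real analytic examples on which all CR functions are
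constant, so that $\Pi$ is smoothing. Dall'Ara \cite{DA} proved that on a real
analytic $X$ with a non-constant real analytic CR function, $\Pi$ is unbounded
on $L^1$, as it is on the sphere. To our knowledge, the following questions
have remained open.

\begin{que}\label{q-reg}
Does the Szeg\H{o} projection of every compact strictly pseudoconvex CR
manifold preserve $\cC^\infty(X)$? Is it bounded on $L^p(X)$ for some $p\ne2$,
or on $H^s(X)$ for some $s>0$?
\end{que}

\begin{que}\label{q-dense}
Are the smooth CR functions always dense in $\Ker\Box_b$? If $\Ker\Box_b$
contains a non-constant function, must it be infinite dimensional?
\end{que}

A parallel question concerns the CR Paneitz operator $P$ in dimension three. It
is essentially self-adjoint, and its eigenfunctions with non-zero eigenvalue
are smooth \cite{Ta24}. Smooth functions are dense in $\Ker P$ when $X$ is
embeddable \cite{Hs15}. Ho and Takeuchi \cite[\S5]{HT} verified this density
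for some non-embeddable tori.

\begin{que}\label{q-pan}
Is $\Ker P\cap\cC^\infty(X)$ always dense in $\Ker P$?
\end{que}

We answer all these questions in the negative, on every contact three-manifold.
From now on, $(X,H)$ is a closed connected three-manifold with a cooriented
contact structure. A \emph{CR structure on $(X,H)$} is one with
$T^{1,0}X\oplus T^{0,1}X=\C\otimes H$, so it is strictly pseudoconvex. We call
it \emph{real analytic} if it is CR diffeomorphic to a real analytic
hypersurface in a complex surface. In particular, our examples are locally
embeddable at every point. The volume form on $X$ is arbitrary.

\begin{thm}\label{t-main}
Let $r\geq2$ be a real number and put $d=\lfloor r/2\rfloor$. There are a real
analytic CR structure on $(X,H)$ and a function $f$, smooth outside a finite
set, with the following properties.
\begin{enumerate}
\item $f\in L^p(X)$ if and only if $p\leq r$.
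\item The functions $1,f,\ldots,f^d$ form a basis of $\Ker\Box_b$. In
particular, every bounded CR function is constant.
\item Let $1<p<\infty$. Then $\Pi$ is bounded on $L^p(X)$ if and only if
\[\max\Big\{p,\frac p{p-1}\Big\}\leq\frac rd\,.\]
For $p>r/d$ it does not even map $\cC^\infty(X)$ into $L^p(X)$.
\end{enumerate}
Every embeddable CR structure on $(X,H)$ is a $\cC^\infty$ limit of such
structures.
\end{thm}

The choice $r=2(m-1)$ gives the strongest irregularity.

\begin{cor}\label{c-main}
For every integer $m\geq2$ there is a real analytic CR structure on $(X,H)$
whose Szeg\H{o} projection has rank $m$ and maps $\cC^\infty(X)$ into no
$L^p(X)$ with $p>2$ and into no $H^s(X)$ with $s>0$. For every $\lambda>0$, the
spectral projection $\Pi_{(0,\lambda]}$ of $\Box_b$ also maps $\cC^\infty(X)$
into none of these spaces.
\end{cor}

This should be compared with the theorem of Hsiao and Marinescu
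\cite[Theorems 1.5 and 4.1]{HM17}, which we use for the last assertion. For
$\lambda>0$, without any closed range assumption, $\Pi_{[0,\lambda]}$ is a
pseudodifferential operator of order $0$ and type $(\frac12,\frac12)$, and so
it preserves $\cC^\infty(X)$.

For $2\leq r<4$, Theorem~\ref{t-main} gives a projection of rank two which is
bounded on $L^r$. The number $4$ is optimal.

\begin{prop}\label{p-four}
If the Szeg\H{o} projection of a CR structure on $(X,H)$ has finite rank
greater than one, then it does not map $\cC^\infty(X)$ into $L^4(X)$.
\end{prop}

Global regularity also fails in examples of infinite rank, even when there are
many CR functions of high finite smoothness.

\begin{thm}\label{t-ck}
For every $k\in\mathbb N$ there is a real analytic CR structure on $(X,H)$ for
which the CR functions of class $\cC^k$ form an infinite dimensional space,
while every smooth CR function is constant. Its Szeg\H{o} projection does not
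preserve $\cC^\infty(X)$. Every embeddable CR structure on $(X,H)$ is a
$\cC^\infty$ limit of such structures.
\end{thm}

The same structures answer Question~\ref{q-pan}.

\begin{thm}\label{t-pan}
For the structures constructed in Theorems~\ref{t-main} and~\ref{t-ck}, and for
every contact form, $\Ker P\cap\cC^\infty(X)$ has dimension at most $1+b_1(X)$
and is not dense in $\Ker P$. In the case of Theorem~\ref{t-ck}, $\Ker P$ is
infinite dimensional.
\end{thm}

The model for $f$ is the function $z_2(1-z_1)^{-\beta}$ on the unit sphere. For
$\beta>\frac12$ it takes every complex value in the ball, arbitrarily near the
point $(1,0)$. We cut a small solid torus out of the hypersurface, away from
this point, and glue it back by the map
\[(\eta,\xi)\longmapsto\Big(\eta,\ \xi+\frac{\varepsilon}{\eta^2\xi}\Big),\]
where $\eta$ is an affine function of $f$. The function $f$ survives, and all
other CR functions become functions of $f$. The singularity then limits which
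functions of $f$ can occur.

Deformations that keep one CR function go back to Nirenberg \cite{Ni74}.
Non-embeddable structures were obtained by gluing embedded ones by Rosay
\cite{Ro89}, and complex surfaces with few functions were constructed by gluing
in \cite{FL22}. The new points here are the rigidity of the explicit map above
and the use of a singular generator.

The paper is organized as follows. Section~\ref{s-prelim} recalls the extension
of CR functions and provides the hypersurfaces from which we start.
Section~\ref{s-gen} states the gluing theorem, Theorem~\ref{t-glue}, and derives
an expansion of CR functions at the singular points. The results on the
Szeg\H{o} projection are proved in Section~\ref{s-szego}, and
Theorem~\ref{t-pan} in Section~\ref{s-pan}. The proof of Theorem~\ref{t-glue}
occupies Section~\ref{s-glue}.

\section{Preliminaries}\label{s-prelim}

\subsection{Extension to a collar}

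Let $M$ be a complex surface and let $X\subset M$ be a compact connected
strictly pseudoconvex hypersurface. By a \emph{defining function} we mean a
smooth function $\rho$ with $X=\{\rho=0\}$ which is strictly plurisubharmonic
and has no critical points near $X$.

\begin{lem}\label{l-ext}
Suppose that $\{-\delta\leq\rho\leq0\}$ is compact, and that $\rho$ is strictly
plurisubharmonic without critical points near this set. Let $L$ be a
holomorphic line bundle on $M$. Then every $L^2$ CR section of $L$ over $X$ is
the boundary value of a holomorphic section on $\{-\delta<\rho<0\}$ which is
$O(|\rho|^{-\nu})$ near $X$ for some $\nu$. If the CR section is smooth, its
extension is smooth up to $X$.
\end{lem}

\begin{proof}
Near each point of $X$ this is Lewy's extension theorem, in its version for CR
distributions; see \cite[Chapters VII and VIII]{BER}. The local extensions are
unique, so they define a section on $\{-t<\rho<0\}$ for some $t>0$.

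Let $t\leq\delta$ be maximal with this property, and suppose that $t<\delta$.
The set $\{\rho>-t\}$ is strictly pseudoconcave along the compact hypersurface
$\{\rho=-t\}$. By the Hartogs--Levi theorem the section extends across each
point of this hypersurface. Take the neighbourhoods to be products with respect
to a tubular neighbourhood. Then each component of an overlap meets
$\{\rho>-t\}$, so the extensions agree. This contradicts the choice of $t$.
\end{proof}

\subsection{Hypersurfaces with a peak pair}

\begin{defn}\label{d-peak}
A \emph{peak pair} for $X\subset M$ is a pair $(z,w)$ of holomorphic functions
on $M$, with $|w|<\frac12$, which has the following properties. The set
$E=X\cap\{w=0\}$ is finite and non-empty, and $\re w>0$ on $X\setminus E$. At
each point of $E$, the functions $(z,w)$ are local coordinates centred at that
point, and near it
\begin{equation}\label{e-peak}
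\{\rho<0\}=\{\re w>\varphi(z,\im w)\},\qquad
\varphi(0)=0,\quad d\varphi(0)=0,\quad \operatorname{Hess}\varphi(0)>0.
\end{equation}
Here $\operatorname{Hess}$ denotes the real Hessian.
\end{defn}

The condition $|w|<\frac12$ can always be arranged by shrinking $M$ and
rescaling $w$.

\begin{lem}\label{l-emb}
Every embeddable CR structure on $(X,H)$ is a $\cC^\infty$ limit of structures
induced on $X$ by embeddings as hypersurfaces with a peak pair.
\end{lem}

\begin{proof}
A CR embedding into $\C^N$ extends to a holomorphic embedding of a one-sided
complex collar of $X$, smooth up to $X$; cf.\ \cite{HL75}. Replace $X$ by a
nearby parallel hypersurface in the interior $M$ of the collar. Thus
$X\subset M\subset\C^N$.

Let $x_0$ be a point of $X$ farthest from the origin, and put
$w(x)=|x_0|^2-\langle x,x_0\rangle$. Then
\begin{equation}\label{e-quad}
2\re w(x)\geq|x-x_0|^2,\qquad x\in X.
\end{equation}
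The differential of $w|_M$ at $x_0$ is not zero. Otherwise the Hessian of
$\re w|_X$ on the complex tangent line at $x_0$ would be the real part of a
complex quadratic form, which \eqref{e-quad} excludes.

Choose an affine function $z$ with $z(x_0)=0$ and $dz\wedge dw\ne0$ on $M$ at
$x_0$. By \eqref{e-quad}, near $x_0$ the hypersurface is a graph
$\re w=\varphi(z,\im w)$ with $\varphi$ as in \eqref{e-peak}. The side
$\re w>\varphi$ is strictly convex, so it is the side $\rho<0$.
\end{proof}

\begin{lem}\label{l-all}
Every $(X,H)$ is contactomorphic to a hypersurface with a peak pair.
\end{lem}

\begin{proof}
By Giroux \cite{Gi02}, $(X,H)$ is a simple three-sheeted contact covering
$\pi:X\to S^3$ of the standard sphere, branched along a transverse link
$\Lambda$.

We recall what this means, cf.\ \cite{Go87}. Let $\alpha_0$ be the pull-back of
the standard contact form. Let $\alpha_\kappa$ be a smooth path of one-forms
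with $\alpha_0\wedge d\dot\alpha_0>0$ along the ramification locus. Since
$d\alpha_0$ vanishes on this locus, $\alpha_\kappa$ is a contact form for small
$\kappa>0$. Such paths form a convex set, so by Gray's theorem the isotopy
class of $\ker\alpha_\kappa$ does not depend on the path. It is the class of
$H$.

After an isotopy, $\Lambda$ is real analytic and avoids the point $(1,0)$. Its
complexification is a union of complex annuli, which are transversal to $S^3$
because $\Lambda$ is a transverse link. A thin spherical shell around $S^3$,
together with these annuli, is therefore diffeomorphic to the product of
$(S^3,\Lambda)$ with an interval. Hence $\pi$ extends to a holomorphic branched
covering of the shell by a complex surface $M$. Near each ramification curve it
has the form $(\tau,v)\mapsto(\tau,v^2)$ in suitable coordinates, where $\tau$
runs over an annulus.

Put $\rho=|\pi|^2-1$. This function has no critical points and is
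plurisubharmonic. It is strictly plurisubharmonic off $\{v=0\}$, and near
$\{v=0\}$ its complex Hessian dominates a positive multiple of $|d\tau|^2$. Let
$\chi$ be a cut-off function equal to $1$ near $0$. Then
\[\rho_\kappa=\rho+\kappa\,\chi(|v|)\,|v|^2\]
is strictly plurisubharmonic near $X_\kappa=\{\rho_\kappa=0\}$ for small
$\kappa>0$.

Identify $X_\kappa$ with $X_0=X$ by the flow of a vector field of size
$O(|v|^2)$, and let $\alpha_\kappa$ be the pull-back of $d^c\rho_\kappa$. Along
$\{v=0\}$ we have $d\dot\alpha_0=dd^c|v|^2$, so this is a path of the above
kind. Thus $X_\kappa$ is contactomorphic to $(X,H)$.

Finally, $X_\kappa$ agrees with $X$ near $\pi^{-1}(1,0)$ if the support of
$\chi$ is small. For small $\kappa$, the functions $z=z_2\circ\pi$ and
$w=\frac15(1-z_1)\circ\pi$ form a peak pair for $X_\kappa$.
\end{proof}

\section{CR structures with a single generator}\label{s-gen}

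Let $X\subset M$ be a hypersurface with a peak pair $(z,w)$, and denote the
complex structure of $M$ by $J$. Let $\mu$ be a holomorphic function without
zeros on the half disc $\{\re w>0,\ |w|<\frac12\}$. Put
\begin{equation}\label{e-f}
f=z\,\mu(w)\qquad\text{on }M^+=\{x\in M;\ \re w(x)>0\}.
\end{equation}
The next theorem is proved in Section~\ref{s-glue}.

\begin{thm}\label{t-glue}
There are a defining function $\rho$ and a neighbourhood $N$ of $X$ with the
following property. Arbitrarily close to $J$ and $\rho$ in the $\cC^\infty$
topology, there are a complex structure $J'$ on $N$ and a function $\rho'$ on
$N$ such that
\[X'=\{\rho'=0\},\qquad\Omega=\{-\tfrac23<\rho'<0\}\]
satisfy the following.
\begin{enumerate}
\item With respect to $J'$, the function $\rho'$ is real analytic and strictly
plurisubharmonic, and it has no critical points. The hypersurface $X'$ is a
graph over $X$, and $\Omega$ is connected and relatively compact in $N$.
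\item Near $E$ we have $J'=J$, and \eqref{e-peak} holds for $\rho'$ with a new
function $\varphi$. Moreover $\overline\Omega\setminus E\subset M^+$, and $f$
is $J'$-holomorphic on $N\cap M^+$.
\item Every $J'$-holomorphic function $u$ on $\Omega$ satisfies
$du\wedge df=0$.
\item Every $J'$-holomorphic two-form on $\Omega$ is zero.
\end{enumerate}
\end{thm}

We give $X'$ the CR structure induced by $J'$. It is real analytic and close to
that of $X$. By Gray's theorem, a diffeomorphism close to the identity carries
its contact structure to that of $X$. In view of Lemmas~\ref{l-emb}
and~\ref{l-all}, it therefore suffices to prove the properties in
Theorems~\ref{t-main}, \ref{t-ck} and~\ref{t-pan} for $X'$, with a suitable
choice of $\mu$. The approximation statements then follow as well.

Fix a point of $E$ and use the coordinates $(z,w)$ near it. For small
$c,w_0>0$, put
\[S=\{w;\ 0<|w|<w_0,\ |\arg w|<\tfrac\pi4\},\qquad
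U=\{(z,w);\ w\in S,\ |z|^2<c|w|\}.\]
Since $\varphi=O(|z|^2+|w|^2)$, we can choose $c$ and $w_0$ so that
$\re w-\varphi\geq\frac12|w|$ on $U$. Then, for some $c_1>0$,
\begin{equation}\label{e-U}
U\subset\Omega,\qquad|\rho'|\geq c_1|w|\quad\text{on }U.
\end{equation}

\begin{lem}\label{l-exp}
For every $J'$-holomorphic function $u$ on $\Omega$ there are constants
$g_j\in\C$ such that
\begin{equation}\label{e-exp}
u(z,w)=\sum_{j=0}^\infty g_j\,\mu(w)^jz^j\qquad\text{on }U.
\end{equation}
\end{lem}

\begin{proof}
The slices of $U$ at fixed $w$ are discs centred at $z=0$. Hence
$u=\sum_j a_j(w)z^j$ with $a_j$ holomorphic on $S$. The equation
$du\wedge df=0$ reads $z\mu'\,\partial_zu=\mu\,\partial_wu$, that is,
$j\mu'a_j=\mu a_j'$ for all $j$. Since $S$ is connected, $a_j\mu^{-j}$ is
constant.
\end{proof}

\section{The Szeg\H{o} projection}\label{s-szego}

\subsection{Projections of finite rank}

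\begin{proof}[Proof of Theorem~\ref{t-main}]
Apply Theorem~\ref{t-glue} with
\[\mu(w)=\frac{w^{-\beta}}{\log(1/w)}\,,\qquad\beta=\frac12+\frac2r\,,\]
using principal branches. The function $f$ is smooth and CR on $X'\setminus E$.

(a) Near a point of $E$, the functions $z$ and $t=\im w$ are coordinates on
$X'$. By \eqref{e-peak}, $|w|$ is comparable there to $\tau=|z|^2+|t|$. Hence
$|f|^p$ is integrable near that point if and only if
\[\int_{\tau<1/2}|z|^p\,\tau^{-\beta p}\,|\log\tau|^{-p}\,dA(z)\,dt
=C_p\int_0^{1/2}\tau^{1-2p/r}\,|\log\tau|^{-p}\,d\tau\]
is finite, where $dA$ is area measure. As $r>1$, this happens exactly when
$p\leq r$.

(b) If $G$ is a polynomial of degree $j\geq1$, then $1+|G(f)|$ is comparable to
$1+|f|^j$. Therefore
\begin{equation}\label{e-poly}
G(f)\in L^p(X')\quad\Longleftrightarrow\quad jp\leq r.
\end{equation}
It follows that $1,f,\ldots,f^d$ lie in $L^2(X')$ and are linearly independent,
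and that the only bounded functions in their span are the constants.

These functions are CR across $E$. Indeed, in dimension three there are
cut-off functions $\chi_\delta$, equal to $1$ near $E$ and supported within
distance $\delta$ of $E$, with $\|d\chi_\delta\|_{L^2}=O(\delta^{1/2})$. For
$j\leq d$ we have $(1-\chi_\delta)f^j\to f^j$ in $L^2$, while
\[\db\big((1-\chi_\delta)f^j\big)=-f^j\,\db\chi_\delta\longrightarrow0
\quad\text{in }L^1.\]

Conversely, let $u\in\Ker\Box_b$, and denote also by $u$ its extension to
$\Omega$ given by Lemma~\ref{l-ext}. By \eqref{e-U}, $|u|\leq C|w|^{-\nu}$ on
$U$. Cauchy's inequalities in $z$, applied to \eqref{e-exp}, give
\[|g_j|\leq C\,w^{-\nu}\big(\sqrt{cw}\,\mu(w)\big)^{-j}
=C\,c^{-j/2}\,w^{2j/r-\nu}\big(\log(1/w)\big)^j,\qquad0<w<w_0.\]
Letting $w\to0$, we find $g_j=0$ for $j>r\nu/2$. Thus $u=G(f)$ on $U$ for a
polynomial $G$. Both sides are holomorphic on the connected set $\Omega$, so
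they agree on $\Omega$. Taking boundary values, $u=G(f)$ almost everywhere on
$X'$. By \eqref{e-poly}, $G$ has degree at most $d$.

(c) Let $e_0,\ldots,e_d$ be an orthonormal basis of $\Ker\Box_b$, so that
$\Pi u=\sum_j(u\,|\,e_j)\,e_j$. Put $p'=p/(p-1)$. If $\max\{p,p'\}\leq r/d$,
then every $e_j$ lies in $L^p\cap L^{p'}$ by \eqref{e-poly}, and $\Pi$ is
bounded on $L^p$.

The space $\Pi(\cC^\infty(X'))$ is dense in the finite dimensional space
$\Ker\Box_b$, hence equal to it. So it contains $f^d$, which is not in $L^p$
for $p>r/d$. Since $\Pi$ is self-adjoint, it is then unbounded on $L^{p'}$ as
well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-main}]
Take $r=2(m-1)$, so that $d=m-1$. There is a smooth function $h$ with
$\Pi h=f^d$. This function lies in no $L^p$ with $p>2$. By the Sobolev
embedding theorem it lies in no $H^s$ with $s>0$. Since $\Pi_{[0,\lambda]}h$ is
smooth by \cite[Theorem 4.1]{HM17}, the function
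$\Pi_{(0,\lambda]}h=\Pi_{[0,\lambda]}h-f^d$ lies in none of these spaces
either.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-four}]
Suppose that $\Pi$ has finite rank and maps $\cC^\infty(X)$ into $L^4(X)$. As
above, $\Ker\Box_b=\Pi(\cC^\infty(X))$, so $\Ker\Box_b\subset L^4(X)$.

Let $u,v\in\Ker\Box_b$. Friedrichs' lemma gives smooth functions $u_j$ with
$u_j\to u$ and $\db u_j\to0$ in $L^2$. Then $u_jv\to uv$ and
$\db(u_jv)=v\,\db u_j\to0$ in $L^1$. Hence $uv\in L^2(X)$ is CR, and
$\Ker\Box_b$ is a finite dimensional algebra.

Each $u\in\Ker\Box_b$ thus satisfies a polynomial equation, and so takes
finitely many values outside a null set. The indicator function of each of its
level sets is a polynomial in $u$, hence a real CR function. Such a function is
annihilated by the sections of $T^{0,1}X$ and $T^{1,0}X$ and by their brackets,
so it is constant. Therefore $u$ is constant, and $\Pi$ has rank one.
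\end{proof}

\subsection{CR functions of finite smoothness}

\begin{proof}[Proof of Theorem~\ref{t-ck}]
Apply Theorem~\ref{t-glue} with $\mu(w)=w^\gamma$, where $\gamma>k$ is
irrational. The function $w^\gamma$ is of class $\cC^k$ on the closed right
half plane. Hence $f=zw^\gamma$ is a non-constant CR function of class $\cC^k$
on $X'$, and its powers are linearly independent.

Let $u$ be a smooth CR function on $X'$. By Lemma~\ref{l-ext} its extension to
$\Omega$ is smooth up to $X'$. By \eqref{e-exp},
\[\partial_z^ju(0,w)=j!\,g_j\,w^{j\gamma},\qquad0<w<w_0,\]
and the left side is smooth up to $w=0$. For $j\geq1$ the number $j\gamma$ is
not an integer, so $g_j=0$. Thus $u$ is constant on $U$, hence on $\Omega$ and
on $X'$.

Finally, $\Pi(\cC^\infty(X'))$ is dense in $\Ker\Box_b$. It therefore contains
a non-constant CR function, which cannot be smooth.
\end{proof}

\section{The kernel of the CR Paneitz operator}\label{s-pan}

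Let $\theta$ be a contact form and let $(\theta,\theta^1,\theta^{\bar1})$ be a
local admissible coframe with $d\theta=i\theta^1\wedge\theta^{\bar1}$.
Subscripts denote Tanaka--Webster covariant derivatives, and $A_{11}$ is the
torsion. The CR Paneitz operator is
\[Pu=(P_1u)_{,\bar1}\,,\qquad P_1u=u_{\bar111}+iA_{11}u_{\bar1}.\]
It is real, and its maximal extension to $L^2$ is self-adjoint
\cite[Theorem 1.1]{Ta24}. The formula shows that $\Ker\Box_b\subset\Ker P$.

Put $\sigma_u=(P_1u)\,\theta\wedge\theta^1$. The structure equations give
\begin{equation}\label{e-sigma}
d\sigma_u=(Pu)\,\theta\wedge\theta^1\wedge\theta^{\bar1}.
\end{equation}
We also use the operator
\[d^c_{\rm CR}u=\tfrac i2\big(u_{\bar1}\theta^{\bar1}-u_1\theta^1\big)
-\tfrac12\big(u_{1\bar1}+u_{\bar11}\big)\theta.\]
For real $u$ it satisfies
\begin{equation}\label{e-ddc}
d\,d^c_{\rm CR}u=\sigma_u+\overline{\sigma_u}\,;
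\end{equation}
see \cite[\S3]{Ta20} or \cite[\S2]{HT}.

\begin{proof}[Proof of Theorem~\ref{t-pan}]
Let $u$ be a smooth real function on $X'$ with $Pu=0$. By \eqref{e-sigma},
$\sigma_u$ is closed. Locally, $\sigma_u$ is a function times the pull-back of
a nowhere vanishing $J'$-holomorphic two-form, and closedness means that this
function is CR. So $\sigma_u$ is a CR section of the canonical bundle of
$(N,J')$. By Lemma~\ref{l-ext} and Theorem~\ref{t-glue}(d), $\sigma_u=0$.

By \eqref{e-ddc} we now have a linear map $u\mapsto[d^c_{\rm CR}u]$ from the
smooth real elements of $\Ker P$ to $H^1(X',\R)$. If $u$ is in its kernel, then
$2d^c_{\rm CR}u=dv$ for a smooth real function $v$. The $\theta^{\bar1}$
components give $v_{\bar1}=iu_{\bar1}$. So $u+iv$ is a smooth CR function, and
is therefore constant. Since $P$ is real, we conclude that
\[\dim_\C\big(\Ker P\cap\cC^\infty(X')\big)\leq1+b_1(X').\]

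In particular this space is closed in $L^2(X')$. It does not contain
$f\in\Ker P$, since $f$ is not smooth. In the case of Theorem~\ref{t-ck}, all
powers of $f$ lie in $\Ker P$.
\end{proof}

\section{Proof of Theorem~\ref{t-glue}}\label{s-glue}

\subsection{Coordinates}

There is a point $q\in X\setminus E$ at which $df$ does not vanish on
$T^{1,0}_qX$. Otherwise $f$ would be annihilated by the sections of $T^{1,0}X$
and $T^{0,1}X$ and by their brackets. Then $df$ would vanish along
$X\setminus E$, whereas $\partial_zf=\mu(w)\ne0$ near $E$.

Take a defining function $\rho$, and let $-\zeta_0$ be its Levi polynomial at
$q$ in some local chart. Then $\eta_0=f-f(q)$ and $\zeta_0$ are holomorphic
coordinates centred at $q$, and
\[\rho=-\re\zeta_0+\mathcal L(\eta_0,\zeta_0)+O\big(|(\eta_0,\zeta_0)|^3\big),\]
where $\mathcal L$ is a positive definite Hermitian form. Write
$\mathcal L(\eta_0,0)=b|\eta_0|^2$. For $\delta>0$ put
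\[\eta=\sqrt{b/\delta}\;\eta_0,\qquad\zeta=\zeta_0/\delta-1,\qquad
B=\{|\eta|\leq2,\ |\zeta|\leq2\}.\]
As $\delta\to0$, the set $B$ shrinks to $q$. In the coordinates $(\eta,\zeta)$,
the function $\rho/\delta$ converges uniformly on $B$ to
\[\rho_0=|\eta|^2-\re\zeta-1.\]

We fix a small $\delta$, shrink $M$ if necessary, and replace $\rho$ by
$\rho/\delta$. We may then assume that $\{|\rho|\leq1\}$ is compact, that
$\rho$ is strictly plurisubharmonic without critical points on it, and that
\begin{equation}\label{e-model}
B\subset M^+,\qquad\{-1\leq\rho\leq0\}\setminus E\subset M^+,\qquad
|\rho-\rho_0|<0.01\ \text{ on }B.
\end{equation}
The second inclusion follows from \eqref{e-peak} near $E$, and from compactness
elsewhere. On $B$, the function $f$ is a non-constant affine function of
$\eta$. Put
\[a=0.01,\qquad N=\{|\rho|<0.7\},\qquad N_1=\{|\rho|<0.75\}.\]
By \eqref{e-model},
\begin{equation}\label{e-eta}
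0.4<|\eta|<1.4\qquad\text{on }N_1\cap B\cap\{|\zeta|\leq5a\}.
\end{equation}

\subsection{The new complex structure}

Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,a/2]$ and $\chi=1$
on $[a,\infty)$. Put
\[W=\{(\eta,\xi)\in\C^2;\ \tfrac13<|\eta|<\tfrac32,\ |\xi|<4a\}.\]
For $0<\varepsilon<a^2/20$, define $\Psi:W\to B$ by
\[\Psi(\eta,\xi)=(\eta,\zeta),\qquad
\zeta=\xi+\chi(|\xi|)\,\frac{\varepsilon}{\eta^2\xi}\,.\]
Then $|\zeta-\xi|\leq18\varepsilon/a<a$, and $\Psi$ tends to the identity with
all derivatives as $\varepsilon\to0$. For small $\varepsilon$ it is a
diffeomorphism onto an open set, and it is holomorphic where $|\xi|>a$. The
compact set
\[K=\Psi\big(\{0.4\leq|\eta|\leq1.4,\ |\xi|\leq a\}\big)\]
lies in $B\cap\{|\zeta|<2a\}$.

Define $J'$ to be $J$ on $N_1\setminus K$, and to be the image under $\Psi$ of
the standard complex structure on $N_1\cap\Psi(W)$. By \eqref{e-eta}, a point
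in both open sets has $|\xi|>a$, so the two definitions agree there. Thus $J'$
is an integrable complex structure on $N_1$. It equals $J$ near $E$, and it
tends to $J$ as $\varepsilon\to0$. Since $\Psi$ preserves $\eta$, the function
$f$ is $J'$-holomorphic on $N_1\cap M^+$. We take $\varepsilon$ so small that
$\rho$ is strictly plurisubharmonic for $J'$ on $\overline N$.

The complex structure $J'$ makes $N_1$ a real analytic manifold. By Grauert's
embedding theorem \cite{Gr58}, real analytic functions are dense in
$\cC^\infty(N_1)$. In particular they realize all $1$-jets on the finite set
$E$. So we can approximate $\rho$ on $\overline N$ by a real analytic function
$\rho'$ which has the same $1$-jet as $\rho$ at each point of $E$. We restrict
$\rho'$ to $N$ and require $|\rho'-\rho|<0.01$.

If the approximation is close enough in $\cC^2$, then $\rho'$ is strictly
plurisubharmonic and increases along the gradient lines of $\rho$. This gives
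(a).

In fixed small neighbourhoods of the points of $E$, the hypersurface $X'$ is
the graph of a strictly convex function $\varphi$ with $\varphi(0)=0$ and
$d\varphi(0)=0$. Hence $\re w>0$ on $\overline\Omega\setminus E$ there. Outside
these neighbourhoods the same inequality follows from \eqref{e-model} and
compactness, once $\rho'$ is close enough to $\rho$. This gives (b). We also
record that
\begin{equation}\label{e-collar}
B\cap\{-0.6<\rho_0<-0.1\}\subset\Omega.
\end{equation}

\subsection{Holomorphic functions}

Let $u$ be $J'$-holomorphic on $\Omega$. By \eqref{e-collar}, $\Psi$ maps
\[W_1=\{0.7<|\eta|<0.9,\ |\xi|<4a\}\]
into $\Omega$. So $u_1=u\circ\Psi$ is holomorphic on $W_1$.

Next, $J'=J$ where $|\zeta|>2a$. By \eqref{e-collar}, $u$ is holomorphic in the
coordinates $(\eta,\zeta)$ on the set
\[\{2a<|\zeta|<0.8,\quad 0.4+\re\zeta<|\eta|^2<0.9+\re\zeta\}.\]
Its Laurent coefficients with respect to $\eta$ are holomorphic functions on
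the connected annulus $2a<|\zeta|<0.8$. For $\re\zeta<-0.4$ the slice at
$\zeta$ is a full disc. Hence the coefficients of the negative powers of $\eta$
vanish there, and so they vanish identically. It follows that $u$ extends from
this set to a holomorphic function $u_2$ on
\[W_2=\{|\eta|<0.9,\ 2a<|\zeta|<5a\}.\]
By construction,
\begin{equation}\label{e-match}
u_1(\eta,\xi)=u_2\Big(\eta,\ \xi+\frac\varepsilon{\eta^2\xi}\Big),
\qquad0.7<|\eta|<0.9,\quad3a<|\xi|<4a.
\end{equation}

The circle action $(\eta,\xi)\mapsto(e^{it}\eta,e^{-it}\xi)$ preserves $W_1$
and $W_2$, and it commutes with the map in \eqref{e-match}. So \eqref{e-match}
holds separately for the components of each weight $l\in\mathbb Z$. Write the
Laurent expansions as
\[u_1=\sum_{j\in\mathbb Z,\ k\geq0}a_{j,k}\,\eta^j\xi^k,\qquad
u_2=\sum_{j\geq0,\ k\in\mathbb Z}b_{j,k}\,\eta^j\zeta^k.\]
The components of weight $l$ are $\eta^lA_l(\eta\xi)$ and
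$\eta^lB_l(\eta\zeta)$, where
\[A_l(s)=\sum_{k\geq0}a_{l+k,k}\,s^k,\qquad
B_l(s)=\sum_{k\geq-l}b_{l+k,k}\,s^k.\]
The function $A_l$ is holomorphic for $|s|<3.6a$. The function $B_l$ is
meromorphic for $|s|<4.5a$, with at most a pole at $0$. Equation
\eqref{e-match} becomes
\begin{equation}\label{e-AB}
A_l(s)=B_l\Big(s+\frac\varepsilon s\Big),\qquad2.1a<|s|<3.6a.
\end{equation}

On the larger annulus $\frac12\sqrt\varepsilon<|s|<3.6a$ we have
\[|s+\varepsilon/s|<3.6a+2\sqrt\varepsilon<4.5a.\]
Both sides of \eqref{e-AB} are therefore meromorphic on this annulus, and the
identity persists there. The right side is unchanged by
$s\mapsto\varepsilon/s$. Hence
\[A_l(s)=A_l(\varepsilon/s)\qquad\text{for }|s|=\sqrt\varepsilon.\]
On this circle the left side contains only non-negative powers of $s$, and the
right side only non-positive powers. So every $A_l$ is constant, and $u_1$ does
not depend on $\xi$. Thus $du\wedge df=0$ on the open set $\Psi(W_1)$, and
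hence on the connected set $\Omega$. This proves (c).

\subsection{Holomorphic two-forms}

Let $\sigma$ be a $J'$-holomorphic two-form on $\Omega$. Write
$\Psi^*\sigma=u_1\,d\eta\wedge d\xi$ on $W_1$, and
$\sigma=u_2\,d\eta\wedge d\zeta$ where $|\zeta|>2a$. As before, $u_2$ extends
holomorphically to $W_2$. The right side of \eqref{e-match} now acquires the
Jacobian factor $1-\varepsilon/(\eta\xi)^2$, which is invariant under the
circle action. In place of \eqref{e-AB} we obtain
\[s\,A_l(s)=\Big(s-\frac\varepsilon s\Big)\,B_l\Big(s+\frac\varepsilon s\Big).\]
This identity again continues to the circle $|s|=\sqrt\varepsilon$, where its
right side changes sign under $s\mapsto\varepsilon/s$. Since $sA_l(s)$ contains
only positive powers of $s$, it vanishes. Hence $u_1=0$, and $\sigma=0$ on
$\Omega$. This proves (d) and completes the proof of Theorem~\ref{t-glue}.
\qed

\end{document}
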